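\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The asymptotics of multi-band sine-kernel determinants on several intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a stationary determinantal process whose spectrum consists of several bands, the probability of a gap on several intervals is a truncated Wiener-Hopf determinant with a symbol vanishing on several intervals. For arbitrary compactly supported step functions $v,w$ with values in $[0,1]$ we show that
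$$
\log\det\Big(I-v(x)\,w\big(\tfrac{1}{is}\tfrac{d}{dx}\big)\Big)=-cs^2+bs+O(\log s),\qquad s\to\infty,
$$
where $c$ and $b$ are given in terms of a canonical family of filtrations and its algebraic curve. We also determine, up to a power of $s$, the best constant in the uncertainty principle for a pair $E$, $sF$ of finite unions of intervals. Both error terms are of optimal order, and no genericity is assumed. The proof uses an exact identity involving Donaldson's functional in place of the steepest descent method.
\end{abstract}

\section{Introduction}

Let $v,w:\R\to[0,1]$ be nonzero step functions with compact support. Let $x_1<\dots<x_n$ and $\xi_1<\dots<\xi_m$ be their respective discontinuities, and put
$$
\sigma_k=v(x_k-0)-v(x_k+0),\qquad \epsilon_j=w(\xi_j-0)-w(\xi_j+0).
$$
For $s>0$ we denote by $W_s$ the convolution operator on $L^2(\R)$ with the kernel
\begin{equation}\label{kernel}
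W_s(x-y)=\frac1{2\pi}\int_\R w(\xi/s)e^{i\xi(x-y)}\,d\xi=\sum_{j=1}^m\epsilon_j\,\frac{e^{is\xi_j(x-y)}}{2\pi i(x-y)}.
\end{equation}
This paper is about the trace class operator $K_s=\sqrt v\,W_s\sqrt v$ and the determinant
$$
D(s)=\det(I-K_s).
$$
The basic case is $v=\chi_E$, $w=\chi_F$, where $E$ and $F$ are finite unions of compact intervals. Then $K_s=P_EQ_{sF}P_E$, where $P_E$ and $Q_{sF}$ are the orthogonal projections onto the functions with support in $E$ and with spectrum in $sF$.

Our main result is that for all $v$ and $w$,
\begin{equation}\label{main}
\log D(s)=-cs^2+bs+O(\log s),\qquad s\to\infty.
\end{equation}
For all $E$ and $F$ we also prove that
\begin{equation}\label{main2}
\log\big(1-\|P_EQ_{sF}\|^2\big)=-2\kappa s+O(\log s),\qquad s\to\infty.
\end{equation}
The constants are given in (\ref{defc}), (\ref{defb}) and (\ref{defkappa}). The error terms cannot be improved, since logarithmic terms are present already for $E=F=[-1,1]$.

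\vspace{2ex}
For $w=\chi_{[-1,1]}$ the kernel (\ref{kernel}) is the sine kernel of Random Matrix Theory. In general $W_1$ is the kernel of a stationary determinantal point process. If $w=\chi_F$, it describes free fermions with the Fermi sea $F$; see \cite{Wa} for models in which this set is disconnected. The quantity $D(s)$ is the expectation of $\prod(1-v(x/s))$, the product being over the points of the process. For $v=\chi_E$ it is the probability that $sE$ contains no point. The reciprocal of $1-\|P_EQ_{sF}\|^2$ is the best constant in the inequality $\|f\|^2\le C\int_{\R\setminus E}|f|^2$ for functions with spectrum in $sF$.

Much is known when $w=\chi_{[-1,1]}$. For one interval, Dyson's formula \cite{Dy}, including its constant, was proved by Krasovsky \cite{Kr} and Ehrhardt \cite{E1}. Its hard edge analogue is due to Ehrhardt \cite{E2} and to Deift, Krasovsky and Vasilevska \cite{DKV}, and Liu and Zhang \cite{LZ} have recently treated all $\beta$-ensembles. Several intervals were considered by Widom \cite{W} and by Deift, Its and Zhou \cite{DIZ}. Fahs and Krasovsky \cite{FK} found the constant for two intervals; see \cite{BCL,XZZ} for related kernels. Charlier \cite{Ch} treated step functions $v$ which equal one on at most one interval. For two single intervals, (\ref{main2}) follows from the results of Fuchs \cite{Fu} and Slepian \cite{Sl}.

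Since the Fourier transform interchanges $v$ and $w$, these results apply whenever one of the two functions is the indicator of an interval. When $E$ and $F$ are both disconnected, the theorem of Landau and Widom \cite{LW} describes the eigenvalues of $K_s$ which stay away from $0$ and $1$. However, $D(s)$ is governed by the eigenvalues which are exponentially close to $1$. For these there are bounds, such as Nazarov's inequality \cite{Na}, but we know of no published asymptotic formula.

The difficulty is that the associated Riemann-Hilbert problem has size $m\times m$, or $n\times n$ after a Fourier transform \cite{JMMS,HI}. The steepest descent method would require a $g$-function on a curve which need not be hyperelliptic, and a local parametrix for every singularity which this curve may have. We are going to avoid local parametrices altogether.

\vspace{2ex}
Let us describe the object which replaces the $g$-function. A {\em filtration} is a function on $\R^m$ of the form
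$$
U(f)=\max\{u_j:\ (Tf)_j\neq0\},\qquad U(0)=-\infty,
$$
with an invertible real matrix $T$ and real numbers $u_j$. We say that $T$ {\em splits} $U$ with the {\em weights} $u_j$. Put
$$
\Xi=\diag(\xi_j),\qquad J=\diag(\epsilon_j),\qquad \one=(1,\dots,1)^T,\qquad N=\one\one^TJ .
$$
Because $\sum\epsilon_j=0$, we have $N\one=0$ and $N^2=0$. Consider a family of filtrations $U(z,\cdot)$, $z\in\C\setminus[x_1,x_n]$. Near a point $x\in(x_k,x_{k+1})$ we always work with its {\em continuation}, which equals $U(z,f)$ above the real axis and $U(z,(I-v(x)N)f)$ below it. The family is called a {\em harmonic filtration} if there is a finite set $Z\supseteq\{x_1,\dots,x_n\}$ such that:
\begin{enumerate}
\item[(H1)] near each point of $\C\setminus Z$ it is split by a constant matrix, with harmonic weights $u_j(z)$;
\item[(H2)] the weights are bounded near $Z$;
\item[(H3)] for large $|z|$ it is split by $I$, with weights $u_j(z)=-\xi_j\Im z+o(1)$.
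\end{enumerate}
We will see that there is exactly one harmonic filtration. It determines $c$ by
\begin{equation}\label{defc}
u_j(z)=-\Im\Big(\xi_jz-\frac{\mu_j}{z}\Big)+O(|z|^{-2}),\qquad c=\frac12\sum_{j=1}^m\xi_j\Re\mu_j .
\end{equation}
Its weights are the branches of $-\Im\int\lambda\,dz$ on an $m$-sheeted algebraic curve, on which $\lambda\,dz$ therefore has real periods.

\vspace{2ex}
The proof consists of three steps.

{\em Step 1:} In Section \ref{s2} we use the positivity of $I-K_s$ to get rough bounds on the solution $\Psi$ of the Riemann-Hilbert problem. In Section \ref{s3} we obtain the harmonic filtration as a limit of $s^{-1}\log\|\Psi(z)f\|$ along a suitable sequence.

{\em Step 2:} In Section \ref{s4} we prove an exact formula for the derivative of $\log D(s)$. It contains an arbitrary Hermitian metric $h_s$, and Donaldson's functional of $h_s$ relative to the flat metric $\Psi^*\Psi$. This functional is $O(\log s)$ if the total curvature of $h_s$ is bounded. The curvature does not have to be small.

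{\em Step 3:} In Section \ref{s5} we build such a metric from the harmonic filtration. Section \ref{s6} contains the conclusion and an example.

\vspace{2ex}
Several ingredients come from other areas. The fact that WKB limits give harmonic maps into spaces of non-archimedean norms (buildings) is due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. Spectral curves for the equations at hand were studied by Takasaki \cite{Ta}. Donaldson's functional was introduced in \cite{Do1} and related to determinants in \cite{Do2}; see \cite{MT} for its role in Fuchsian Riemann-Hilbert problems. Our treatment of Jordan blocks in Section \ref{necks} follows the model metrics of Simpson \cite{Si2}.

\section{Notation and a priori estimates}\label{s2}

We assume that $s$ is large, and $C$, $\delta$ denote positive constants independent of $s$. In Sections \ref{s2} and \ref{s3} we also move the points $x_k$, $\xi_j$, keeping the jumps $\sigma_k$, $\epsilon_j$ fixed. The constants of the present section are locally uniform in these points. The standard basis of $\R^m$ is $e_1,\dots,e_m$, and $dA$ is the area measure.

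\begin{lemma}\label{l21}
We have $\|(I-K_s)^{-1}\|\le e^{Cs}$ and $|\log D(s)|\le Cs^2$. Moreover, if $f\in L^2(\R)$ has spectrum in $[s\xi_1,s\xi_m]$, then
\begin{equation}\label{endpt}
|f(x_k)|^2\le Cs^2\int_\R(1-v)|f|^2\,dx .
\end{equation}
\end{lemma}
\begin{proof}
Nazarov's inequality \cite{Na} states that $\|f\|^2\le Ce^{C|E||F|}\int_{\R\setminus E}|f|^2$ if $f$ has spectrum in $F$. Applied to $[x_1,x_n]$ and $[s\xi_1,s\xi_m]$, it gives $0\le K_s\le 1-e^{-Cs}$. By convexity, $-\log D\le Cs\tr K_s\le Cs^2$.

Now let the integral in (\ref{endpt}) equal one. Then $\|f\|\le e^{Cs}$, and hence $|f(z)|\le e^{Cs}$ for $|z-x_k|\le2$. Thus $f$ differs by at most one on $|z-x_k|\le 1$ from a Taylor polynomial of degree $O(s)$. This polynomial has bounded $L^2$-norm on an interval with endpoint $x_k$ on which $v<1$. Expanding in Legendre polynomials shows that its value at $x_k$ is $O(s)$.
\end{proof}

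Put $\eta(z)=e^{isz\Xi}\one$, and let $\varphi$ be the entire vector function which satisfies $\varphi=\eta+W_s(v\varphi)$. Thus $\sqrt v\varphi_j=(I-K_s)^{-1}\sqrt v\eta_j$. For $z\notin[x_1,x_n]$ define
$$
Y(z)=I+\frac1{2\pi i}\int\frac{v(y)\varphi(y)\eta(y)^*J}{z-y}\,dy=I+\frac{Y_1}{z}+\dots,\qquad
\ell(z)=\frac1{2\pi i}\int\frac{v(y)\,dy}{z-y},
$$
and $\Psi(z)=Y(z)e^{isz\Xi}$. The following facts about integrable operators are standard \cite{IIKS,HI}.

\begin{proposition}\label{p22}
\begin{enumerate}
\item[(a)] $\Psi=\Phi\,(I+\ell N)$, where $\Phi$ is entire and $\det\Phi=1$. On compact sets $\|\Phi^{\pm1}\|\le e^{Cs}$. Moreover, $\Psi\one=\varphi$.
\item[(b)] $\Psi'=isA\Psi$, where
$$
A(z)=\Xi+\sum_{k=1}^n\frac{A_k}{z-x_k},\qquad A_k=\frac{\sigma_k}{2\pi s}\varphi(x_k)\varphi(x_k)^*J .
$$
We have $\tr A_k=0$ and $\sum A_k=[Y_1,\Xi]$.
\item[(c)] $\partial_s\log D=-i\tr(\Xi Y_1)$ and $\partial_{x_k}\partial_{\xi_j}\log D=-\frac{s}{2\pi}\sigma_k\epsilon_j|\varphi_j(x_k)|^2$.
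\item[(d)] $\tr K_s(I-K_s)^{-1}=\frac1{2\pi i}\int v\,\varphi^*J\varphi'\,dx$.
\end{enumerate}
\end{proposition}
\begin{proof}
The equation for $\varphi$ says that $Y\eta=\varphi$. Hence Plemelj's formula gives $\Psi_+=\Psi_-(I-vN)$ on the real line, and $\Phi=\Psi(I-\ell N)$ is entire. By Liouville's theorem, $\det Y=1$ and $\Psi(\bar z)^*J\Psi(z)=J$. Replacing $w$ by a translate conjugates $K_s$ by a unitary operator, and we may assume for the statement $\det\Phi=1$ that $\tr\Xi=0$; in general $\det\Phi=e^{isz\tr\Xi}$, and only the resulting bound on $\Phi^{-1}$ is used below. The bound on $\Phi$ follows from Lemma \ref{l21} on large circles, and inside them from the maximum principle.

The function $\Psi'\Psi^{-1}=Y'Y^{-1}+isY\Xi Y^{-1}$ is rational, with the residues $-\frac{\sigma_k}{2\pi i}(\Phi N\Phi^{-1})(x_k)$. On the real line $\Phi N\Phi^{-1}=\varphi\varphi^*J$. This gives (b).

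Put $I_j=\int v\varphi_j\bar\eta_j\,dx$, so that $(Y_1)_{jj}=\epsilon_jI_j/(2\pi i)$. Differentiating (\ref{kernel}) we get $\partial_s\log D=-\frac1{2\pi}\sum\epsilon_j\xi_jI_j$ and $\partial_{\xi_j}\log D=-\frac s{2\pi}\epsilon_jI_j$. The resolvent identity gives $\partial_{x_k}I_j=\sigma_k|\varphi_j(x_k)|^2$. This proves (c). Finally, taking the commutator with multiplication by $x$ shows that $K_s(I-K_s)^{-1}$ has the kernel $\sqrt{v(x)v(y)}\,\varphi(y)^*J\varphi(x)/(2\pi i(x-y))$.
\end{proof}

Although $\varphi$ can be exponentially large, it is not so at the points $x_k$.

\begin{lemma}\label{l23}
We have $\int(1-v)|\varphi_j-\eta_j|^2dx\le Cs$ and $\|A_k\|\le Cs^2$. Moreover, for almost all $(x_1,\dots,x_n,\xi_1,\dots,\xi_m)$ the matrices $A_k$ are bounded along some sequence $s\to\infty$.
\end{lemma}
\begin{proof}
Put $g=\sqrt v\varphi_j$ and $\tilde g(t)=\int\sqrt v\,g\,e^{-istx}dx$. Then $\tilde g(\xi_j)=I_j$. By Plancherel's theorem, and by (\ref{endpt}) with $v$ and $w$ interchanged,
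$$
I_j=\langle(I-K_s)g,g\rangle\ge\frac s{2\pi}\int(1-w)|\tilde g|^2dt\ge\frac{I_j^2}{Cs}.
$$
Hence $I_j\le Cs$. The function $f=\varphi_j-\eta_j=W_s\sqrt v\,g$ satisfies $\|f\|^2\le\langle K_sg,g\rangle$ and $\sqrt vf=K_sg$. Therefore
$$
\int(1-v)|f|^2dx\le\langle K_s(I-K_s)g,g\rangle\le I_j\le Cs .
$$
Now (\ref{endpt}) gives $|\varphi_j(x_k)|^2\le Cs^3$, which is the bound on $A_k$.

Integrate the second identity in Proposition \ref{p22}(c) over a box of parameters. Since $|\log D|\le Cs^2$, the integral of $s^{-1}|\varphi_j(x_k)|^2$ is bounded. The last statement follows from Fatou's lemma, applied to the sum over $j$ and $k$.
\end{proof}

\begin{lemma}\label{l24}
\begin{enumerate}
\item[(a)] Let $X$ be analytic for $R\le|z|\le\infty$ with $X(\infty)=I$. If $X'=is[\Xi,X]+\Pi X$ and $\|\Pi(z)\|\le\gamma|z|^{-2}$, then $\|X(z)^{\pm1}\|\le e^{2\gamma/|z|}$.
\item[(b)] $\|Y(z)^{\pm1}\|\le C$ for $|z|=s^5$.
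\end{enumerate}
\end{lemma}
\begin{proof}
(a): Integrate along the horizontal ray from $z$ which points away from the imaginary axis. Conjugation by the unitary matrix $e^{is\Xi\Re z}$ removes the commutator, and Gronwall's inequality applies.

(b): Let $Y_1^\circ$ be the off-diagonal part of $Y_1$. Since $[Y_1^\circ,\Xi]=\sum A_k$, it is $O(s^2)$. The function $X=(I+Y_1^\circ/z)^{-1}Y$ satisfies the assumptions of (a) with $R=s^3$ and $\gamma=Cs^5$, because the terms of order $1/z$ in $\Pi$ cancel.
\end{proof}

\section{Several results about harmonic filtrations}\label{s3}

\subsection{Basic facts}

Suppose that $U:\R^m\to[-\infty,\infty)$ satisfies $U(0)=-\infty$, $U(tf)=U(f)$ for $t\ne0$, and $U(f+g)\le\max(U(f),U(g))$. Its sublevel sets form a chain of subspaces. Hence it is a filtration, except that some weights may be $-\infty$. If $m$ vectors have distinct finite values of $U$, they are the columns of $T^{-1}$ for a splitting matrix $T$.

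If $T$ splits $U$ and $S$ is invertible, then $ST$ splits $U$ with the same weights if and only if
\begin{equation}\label{tri}
S_{jl}=0\quad\text{whenever}\quad u_j>u_l .
\end{equation}

Since the $A_k$ have rank at most one and trace zero,
\begin{equation}\label{curve}
\det(\lambda-A(z))=\lambda^m+a_1\lambda^{m-1}+a_2(z)\lambda^{m-2}+\dots+a_m(z),
\end{equation}
where $a_1$ is constant and $a_l(z)\prod_k(z-x_k)$ is a polynomial of degree at most $n$. At $z=\infty$ the roots are the distinct numbers $\xi_j$. These properties pass to limits. They imply that the roots are distinct outside a finite set, and that they are $O(|z-x_k|^{-1/2})$ near $x_k$.

\begin{theorem}\label{t31}
There exists exactly one harmonic filtration. The functions $\lambda_j=-2i\,\partial_zu_j$ are the roots of a polynomial of the form (\ref{curve}).
\end{theorem}

Uniqueness is easy. Let $U$ and $U'$ be harmonic filtrations, and consider $\max_{f\ne0}(U'(z,f)-U(z,f))$. This function is single-valued, and locally it equals $\max_j(U'(z,T^{-1}e_j)-u_j(z))$. Hence it is subharmonic outside a finite set. It is bounded and tends to zero at infinity. Thus $U'\le U$, and by symmetry $U'=U$.

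\subsection{Existence}

\begin{proposition}\label{p32}
Consider a sequence of values $s\to\infty$, together with a sequence of jump points converging to those of $v$ and $w$. Assume that $\|A_k\|\le\log\log s$ and that the polynomials (\ref{curve}) converge. Then the limit along a free ultrafilter,
$$
U(z,f)=\lim s^{-1}\log\|\Psi(z)f\|,
$$
defines a harmonic filtration for $v$ and $w$. The functions $-2i\,\partial_zu_j$ are the roots of the limiting polynomial.
\end{proposition}
\begin{proof}
Let $Z$ consist of the $x_k$ and the zeros of the discriminant of the limiting polynomial. We use the above definition outside $Z$, and extend by continuity to the points of $Z$ off the cut.

{\em Local form of $\Psi$.} Near $z_0\notin Z$ the eigenvalues $\lambda_j$ of $A$ are uniformly separated. Hence the spectral projections $\pi_j$ and their derivatives are $O((\log\log s)^{m-1})$. Solve $B'=(\sum\pi_j'\pi_j)B$, taking unit eigenvectors as the columns of $B(z_0)$. Then $B^{-1}AB=\diag(\lambda_j)$, and $\Pi=-B^{-1}B'$ has zero diagonal \cite[Sec.~II.4.2]{Ka}. The norms of $B^{\pm1}$ and $\Pi$ are at most $s^{o(1)}$.

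Put $\Omega_j=\int_{z_0}^z\lambda_j$ and $\Omega_{jl}=\Omega_j-\Omega_l$. Choose a direction in which the limits of all $\Im\Omega_{jl}$, $j\ne l$, have nonzero derivative at $z_0$. Take a small thin rhombus centered at $z_0$ whose long diagonal has this direction. For $j\neq l$, one end $z_{jl}$ of that diagonal has the property that $\Im\Omega_{jl}$ increases at a rate at least $\delta$ along all segments from $z_{jl}$ into the rhombus. Put $z_{jj}=z_0$, and consider the equation $X=I+\mathcal LX$ for bounded analytic matrices, where
$$
(\mathcal LX)_{jl}(z)=\int_{z_{jl}}^ze^{is(\Omega_{jl}(z)-\Omega_{jl}(\zeta))}(\Pi X)_{jl}(\zeta)\,d\zeta .
$$
The off-diagonal part of $\mathcal LX$ is at most $s^{-1+o(1)}\|X\|$, and the diagonal part depends only on the off-diagonal part of $X$. Hence $\|\mathcal L^2\|\to0$ and $\mathcal LI\to0$, and there is a solution $X=I+o(1)$. Since $BXe^{is\Omega}$, with $\Omega=\diag(\Omega_j)$, solves the differential equation, we obtain
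$$
\Psi=BXe^{is\Omega}M
$$
with a matrix $M$ independent of $z$. By Proposition \ref{p22}(a), $\|M^{\pm1}\|\le e^{Cs}$. If $z_0$ lies on the cut, $\Psi$ is continued from above, in agreement with the rule for continuing $U$.

For $g\in\R^m$ put $U^*(z,g)=\lim s^{-1}\log\|g^T\Psi(z)^{-1}\|$. With $\omega_j=-\lim\Im\Omega_j$ we have on the rhombus
\begin{equation}\label{loc}
U(z,f)=\max_j\big(\omega_j(z)+\gamma_j(f)\big),\qquad U^*(z,g)=\max_j\big(-\omega_j(z)+\gamma_j^*(g)\big),
\end{equation}
where $\gamma_j(f)=\lim s^{-1}\log|e_j^TMf|$ and $\gamma_j^*(g)=\lim s^{-1}\log|g^TM^{-1}e_j|$. In particular, $U(\cdot,f)$ is subharmonic.

{\em Behavior at infinity.} For large $|z|$ define $B$ in the same way, with $B(\infty)=I$. Because $\sum A_k$ has zero diagonal, $\lambda_j=\xi_j+O(z^{-2})$ uniformly. Lemma \ref{l24}(a) applies to $B^{-1}Y$ with $\gamma=Cs$. It follows that
\begin{equation}\label{inf}
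\begin{split}
U(z,f)&=\max_{f_j\ne0}(-\xi_j\Im z)+O(1/|z|),\\
U^*(z,g)&=\max_{g_j\neq0}(\xi_j\Im z)+O(1/|z|).
\end{split}
\end{equation}

{\em Splitting by real matrices.} The matrices $M$ may degenerate, so (\ref{loc}) does not yet give (H1). Consider the single-valued function
$$
\Gamma(z)=\max_{g\neq0}\Big(U^*(z,g)+\min\{U(z,f):\ g^Tf\neq0\}\Big).
$$
Taking $f$ among the $e_j$ and using (\ref{inf}), we see that $\Gamma(z)\le C/|z|$ for large $|z|$.

On a rhombus fix $j$. Choose a basis $g^1,\dots,g^m$ of $\R^m$ with $\gamma_j^*(\sum t_lg^l)=\max_{t_l\ne0}\gamma_j^*(g^l)$, and let $f^1,\dots,f^m$ be the dual basis. We claim that
\begin{equation}\label{maxmin}
\max_{g\ne0}\Big(\gamma_j^*(g)+\min_{g^Tf\ne0}U(z,f)\Big)=\max_l\big(\gamma_j^*(g^l)+U(z,f^l)\big).
\end{equation}
Given $g$, there is an $l$ with $g^Tf^l\ne0$ and $\gamma_j^*(g)=\gamma_j^*(g^l)$. This proves ``$\le$''. Given $l$, choose $g$ with $g^Tf^l\neq0$ which annihilates the subspace $\{f:U(z,f)<U(z,f^l)\}$. Then the minimum is $U(z,f^l)$, and $\gamma_j^*(g)\ge\gamma_j^*(g^l)$. This proves ``$\ge$''.

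Let $\Gamma_j$ be the right hand side of (\ref{maxmin}) minus $\omega_j$. Then $\Gamma=\max_j\Gamma_j$, so $\Gamma$ is subharmonic outside $Z$. Its gradient is $O(|z-p|^{-1/2})$ near $p\in Z$, so it is bounded there. The maximum principle gives $\Gamma\le0$. On the other hand, applying $\Psi$ to
$$
M^{-1}e_j=\sum_l\big((g^l)^TM^{-1}e_j\big)f^l
$$
shows that $\Gamma_j\ge0$. Hence $\Gamma_j=0$.

Thus one of the non-positive subharmonic functions $\gamma_j^*(g^l)+U(\cdot,f^l)-\omega_j$ vanishes at $z_0$, and therefore identically. For each $j$ we have found a real vector on which $U$ equals $\omega_j$ plus a constant. These $m$ values are distinct for a dense set of $z$. By continuity the vectors split $U$ on the whole rhombus. This proves (H1) and the statement about $\partial_zu_j$. Condition (H2) follows from the bound on the roots.

{\em Condition (H3).} For large $|z|$ the slope of $\omega_l$ in the vertical direction is close to $-\xi_l$. As one moves upwards, the index $l$ at which the maximum for $U(z,e_j)$ in (\ref{loc}) is attained can therefore only decrease. By (\ref{inf}), the mean slope of $U(\cdot,e_j)$ on each vertical unit segment is $-\xi_j+O(1/|z|)$. Hence this index is $j$ for all large $|z|$. Consequently the functions $U(\cdot,e_j)$ are harmonic there, and they are distinct on a dense set. Together with (\ref{inf}) this is (H3).
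\end{proof}

\begin{proof}[Proof of the existence in Theorem \ref{t31}]
By Lemma \ref{l23}, Proposition \ref{p32} applies, with fixed jump points, for almost all parameters. We claim that the resulting polynomials (\ref{curve}) are bounded locally uniformly in the parameters.

By Proposition \ref{p22}(a) the weights are bounded by $C$ on the disk $|z-2i|\le1$. The sum of the $l$ largest weights is subharmonic and bounded there. Hence its gradient is bounded in $L^1$ on the disk $|z-2i|\le1/2$. Taking differences, we see that the same holds for $\max_j|\lambda_j|$, and thus for $|a_l|^{1/l}$. This bounds the coefficients of the polynomial $a_l(z)\prod(z-x_k)$, and proves the claim.

Given arbitrary parameters, approximate them by parameters of this kind. For each approximant choose $s$ from its sequence so large that $\|A_k\|\le\log\log s$ and that (\ref{curve}) is within distance one of its limit. Proposition \ref{p32} applies to a subsequence.
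\end{proof}

\subsection{The exceptional points}

From now on $U$ is the harmonic filtration, and $Z$ is as in the previous proof. Fix $p\in Z$, write $z-p=re^{i\theta}$, and continue $U$ and its weights to all $\theta\in\R$. The $\lambda_j$ are convergent Puiseux series. Hence $u_j=u_j(p)+O(r^{1/2})$, and for $j\neq l$
\begin{equation}\label{puis}
u_j-u_l=r^{q_{jl}}\Big(\Re\big(\gamma_{jl}e^{iq_{jl}\theta}\big)+o(1)\Big),\qquad \gamma_{jl}\neq0 .
\end{equation}
Here either $q_{jl}=0$ and $\gamma_{jl}$ is real, or $q_{jl}\ge1/2$. These expansions can be differentiated, and $q_{jl}\ge\min(q_{jj'},q_{j'l})$. A direction $\theta$ is called {\em critical} if one of the real parts in (\ref{puis}) vanishes. The next lemma is a version of the familiar splitting of Stokes filtrations.

\begin{lemma}\label{l33}
Consider a sufficiently narrow sector with vertex $p$ whose sides are not critical. On its part near $p$, the filtration $U$ is split by one constant matrix.
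\end{lemma}
\begin{proof}
For small $r$, the zero set of each $u_j-u_l$ in the sector is empty or is one arc $\theta=\theta(r)$, analytic in a fractional power of $r$. Two such arcs coincide or are disjoint. They cut the sector into consecutive chambers $\mathcal C_0,\mathcal C_1,\dots$. On a chamber the order of the weights is constant, and by (H1) so are the subspaces $\{f:U(z,f)\le u_j(z)\}$. Hence a matrix which splits $U$ at one point of a chamber does so on its closure.

Suppose that $T$ splits $U$ on $\mathcal C_0\cup\dots\cup\mathcal C_\nu$. By (H1), applied at a point of the next arc, some $T'$ splits $U$ on $\mathcal C_\nu\cup\mathcal C_{\nu+1}$. Let $\mathcal A$ and $\mathcal A'$ be the algebras of matrices which satisfy (\ref{tri}) throughout these two sets. The matrix $S=T'T^{-1}$ is triangular for the order on $\mathcal C_\nu$. Since $u_j-u_l$ changes sign at most once, every such triangular matrix lies in $\mathcal A+\mathcal A'$.

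We can therefore remove the off-diagonal entries of $S$, one diagonal after the other, by multiplying with unipotent elements of $\mathcal A'$ from the left and of $\mathcal A$ from the right. This gives $S'S=S''$ with invertible $S'\in\mathcal A'$ and $S''\in\mathcal A$. The matrix $S'T'=S''T$ splits $U$ on both sets, and the lemma follows by induction.
\end{proof}

\section{A formula for the determinant}\label{s4}

For a smooth function $h$ with values in the positive definite matrices, define its curvature by
$$
\cF(h)=-\frac1{2\pi}\,\partial_{\bar z}\big(h^{-1}\partial_zh\big).
$$
The matrix $h\cF(h)$ is Hermitian. We write $|\cF(h)|$ for the spectral radius of $\cF(h)$, which is its norm with respect to $h$. If $M$ is analytic and invertible, then $\cF(M^*hM)=M^{-1}\cF(h)M$.

For a smooth positive definite $G$ on the Riemann sphere, Donaldson's functional is
$$
\cM(G)=\int_0^1\int_\C\tr\big(\log G\;\cF(G^t)\big)\,dA\,dt .
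$$
We need the following known properties; see \cite{Do1} and \cite[Lemma 3.1 and Sec.~5]{Si1}. A dot denotes the derivative with respect to $s$.
\begin{enumerate}
\item[(D1)] For each smooth family $G_s$ we have $\frac d{ds}\cM(G_s)=\int\tr(G^{-1}\dot G\,\cF(G))\,dA$.
\item[(D2)] The inner integral in $\cM(G)$ is non-decreasing in $t$. In particular, $0\le\cM(G)\le\int\tr(\log G\;\cF(G))\,dA$.
\item[(D3)] $\Delta\log\tr G^{\pm1}\ge-8\pi|\cF(G)|$.
\end{enumerate}

Let $h_s(z)$ be positive definite for $z\notin[x_1,x_n]$. We call this family {\em admissible} if $h_s=\diag(e^{2su_j})$ outside a fixed disk, and if
$$
G_s=(\Psi^*)^{-1}h_s\Psi^{-1}
$$
extends to a positive definite function which is smooth in $z\in\C$ and $s$. Near infinity $u_j=-\Im\Omega_j$ with analytic $\Omega_j=\xi_jz-\mu_j/z+\dots$. Hence there
\begin{equation}\label{Ginf}
G_s=M^*M,\qquad M=e^{is(\Omega-z\Xi)}Y^{-1}=I-\frac{is\diag(\mu_j)+Y_1}{z}+\dots,
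\end{equation}
and $G_s$ is smooth on the sphere.

\begin{theorem}\label{t41}
For each admissible family,
$$
\frac d{ds}\Big(\log D(s)+\cM(G_s)\Big)=-2cs+\int_\C\tr\big(h_s^{-1}\dot h_s\,\cF(h_s)\big)\,dA .
$$
\end{theorem}
\begin{proof}
The function $X=\dot\Psi\Psi^{-1}=\dot\Phi\Phi^{-1}$ is entire, and $X=iz\Xi+O(1)$ at infinity. We have
$$
G^{-1}\dot G=\Psi h^{-1}\dot h\Psi^{-1}-X-G^{-1}X^*G,\qquad \cF(G)=\Psi\cF(h)\Psi^{-1}.
$$
Since $G\cF(G)$ is Hermitian and has compact support, (D1) gives
$$
\frac d{ds}\cM(G)=\int\tr\big(h^{-1}\dot h\,\cF(h)\big)dA-2\Re\int\tr\big(X\cF(G)\big)dA .
$$
By Stokes' theorem on a large disk, (\ref{Ginf}), and Proposition \ref{p22}(c),
$$
\int\tr\big(X\cF(G)\big)dA=-\frac1{4\pi i}\oint\tr\big(XM^{-1}M'\big)dz=\frac12\Big(s\sum_j\xi_j\mu_j+\partial_s\log D\Big).
$$
Now use (\ref{defc}).
\end{proof}

\begin{proposition}\label{p42}
Let $h_s$ be admissible with $|\cF(h_s)|\le s^C$ and $\int|\cF(h_s)|\,dA\le C$. Then $\|G_s^{\pm1}\|\le s^C$ for $|z|\le s^5$, and $0\le\cM(G_s)\le C\log s$.
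\end{proposition}
\begin{proof}
By (\ref{Ginf}) and Lemma \ref{l24}(b), $G_s^{\pm1}$ is bounded on $|z|=s^5$. Using (D3) and the Green function of the disk we get
$$
\log\tr G_s(z)^{\pm1}\le C+4\int\log\frac{2s^5}{|z-\zeta|}\,|\cF(h_s)(\zeta)|\,dA(\zeta)\le C\log s .
$$
In the last step the pointwise bound is used for $|z-\zeta|\le s^{-C}$, and the integral bound elsewhere. Thus $\|\log G_s\|\le C\log s$, and (D2) completes the proof.
\end{proof}

\section{The approximation of the flat metric}\label{s5}

\subsection{A smooth splitting}

Cover $\C\setminus Z$ by finitely many open sets, on each of which $U$ is split by a constant matrix $T_\nu$. We take the exterior of a large disk (with $T_\nu=I$), small disks, and sectors at the points $p\in Z$ as in Lemma \ref{l33}. We choose the sectors so that the closures of their overlaps contain no critical direction. Let $\chi_\nu$ be a subordinate smooth partition of unity which depends only on $\theta$ near each $p$.

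Near a point of an overlap, label the rows of all $T_\nu$ by the weights. If an off-diagonal entry $(T_\nu T_{\nu'}^{-1})_{jl}$ is nonzero, then $u_j\le u_l$ on a neighborhood by (\ref{tri}). The maximum principle then gives $u_j<u_l$. So all these transition matrices are triangular for a common order. We choose the signs of the rows such that their diagonal entries are positive, and put
$$
T=\sum_\nu\chi_\nu T_\nu,\qquad \alpha=dT\,T^{-1},\qquad u=\diag(u_j).
$$
The real matrix $T(z)$ splits $U(z,\cdot)$. It is defined up to the order and the signs of its rows, and the metrics and sums below do not depend on these. Across the cut $T$ is multiplied from the right by the same constant matrices as $\Psi$, which does not affect $\alpha$.

Near each $p$ we multiply the rows of $T$ by positive functions, depending only on $\theta$ for small $r$, so as to replace each $\alpha_{jj}$ by its mean value in $\theta$. Then, for some $r_1\le 1$, the following holds.
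\begin{enumerate}
\item[(T1)] $T=I$ for large $|z|$.
\item[(T2)] For $r\le r_1$, $T$ depends only on $\theta$, and $\alpha_{jj}$ is a constant multiple of $d\theta$. For $j\ne l$ we have $u_j-u_l\le-\delta r^{q_{jl}}$ on the support of $\alpha_{jl}$.
\item[(T3)] Outside the disks $r<r_1$ we have $u_j-u_l\le-\delta$ on the support of $\alpha_{jl}$, $j\neq l$.
\end{enumerate}
Indeed, the inequalities follow from (\ref{puis}) and from compactness, respectively. We define
\begin{equation}\label{defb}
b=\frac1{2\pi}\int_\C\sum_{j=1}^m\langle du_j,\alpha_{jj}\rangle\,dA .
\end{equation}
The integrand has compact support and is $O(r^{-3/2})$ near $Z$. Theorem \ref{t61} will show that $b$ does not depend on the choices made. The rest of this section is the proof of the following statement.

\begin{proposition}\label{p51}
There is an admissible family with $|\cF(h_s)|\le s^C$ and
$$
\int_\C|\cF(h_s)|\,dA\le C,\qquad \int_\C\tr\big(h_s^{-1}\dot h_s\,\cF(h_s)\big)\,dA=b+O(1/s).
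$$
\end{proposition}

\subsection{The first approximation}

For a metric of the form $h=V^*HV$ put $\beta=dV\,V^{-1}=\beta_zdz+\beta_{\bar z}d\bar z$. A direct computation shows that $V\cF(h)V^{-1}$ equals
\begin{equation}\label{curv}
\cF[\beta,H]=-\frac1{2\pi}\big(\partial_{\bar z}\Theta-[\beta_{\bar z},\Theta]\big),\qquad
\Theta=\beta_z+H^{-1}\beta_{\bar z}^*H+H^{-1}\partial_zH,
\end{equation}
and that
\begin{equation}\label{der}
\tr\big(h^{-1}\dot h\,\cF(h)\big)=2\Re\tr\big(\dot VV^{-1}\cF[\beta,H]\big)+\tr\big(H^{-1}\dot H\,\cF[\beta,H]\big).
\end{equation}

Put $\rho=s^{-4}$. For $p\in Z$ we call $r\le2\rho$ the {\em cap} and $2\rho\le r\le r_1$ the {\em neck}. Outside the caps we take $h_s=V^*HV$ with
$$
V=e^{su}T,\qquad \beta=s\,du+e^{su}\alpha e^{-su},\qquad \dot VV^{-1}=u,
$$
and with $H=I$ except in the necks. Since $u$ is harmonic and diagonal, the factor $s\,du$ enters $\cF[\beta,I]$ only together with off-diagonal entries of $\beta$. By (T1) and (T3), the curvature outside the caps and necks is therefore bounded and has compact support.

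Because $\alpha$ is real and triangular, (\ref{curv}) gives
$$
2\Re\tr\big(u\,\cF[\beta,I]\big)=-\frac1{2\pi}\sum_ju_j\operatorname{div}\alpha_{jj}+\frac1{4\pi}\sum_{j\ne l}(u_j-u_l)|\alpha_{jl}|^2e^{2s(u_j-u_l)} .
$$
Integrate this over the complement of the caps. In the first sum we integrate by parts. There is no boundary term, since $\alpha$ has no radial component near $p$, and the result is $b+O(\rho^{1/2})$. In the second sum, a pair with $q=q_{jl}>0$ contributes at most $C\int_0^\infty r^qe^{-\delta sr^q}dr/r=O(1/s)$ in a neck. All other contributions are exponentially small. Hence
\begin{equation}\label{first}
\int_{\C\setminus\text{caps}}2\Re\tr\big(u\,\cF[\beta,I]\big)\,dA=b+O(1/s).
\end{equation}

\subsection{The necks}\label{necks}

With $H=I$ the total curvature of a neck could be of order $\log s$. We now choose $H$ so as to make it bounded. The form $\cF\,dA$ is conformally invariant, so we compute in the coordinate $\zeta=t+i\theta=\log(z-p)$.

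The points $-q_{jl}^{-1}\log s$, for $q_{jl}>0$, divide $[\log2\rho,\log r_1]$ into finitely many intervals whose lengths tend to infinity. Let $[t_-,t_+]$ be one of them, and put $d=\min(t-t_-,t_+-t)$. Say that $j\neq l$ belong to the same {\em block} if $sr^{q_{jl}}\le1$ on this interval. This defines a partition of the indices, and
$$
sr^{q_{jl}}\le e^{-d/2}\ \text{ within a block},\qquad sr^{q_{jl}}\ge e^{d/2}\ \text{ for different blocks}.
$$
Let $\hat u$ be obtained from $u$ by averaging over each block, and let $\hat\alpha$ be the block diagonal part of $\alpha$. By (\ref{puis}) and (T2),
\begin{equation}\label{err}
u-\hat u=O(s^{-1}e^{-d/2}),\qquad [\hat u,\beta]=O(s^{-1}e^{-d/2}).
\end{equation}
Likewise $\beta-s\,d\hat u-\hat\alpha$, its first derivatives, and its commutators with $s\nabla\hat u$ are all $O(e^{-d/2})$.

Suppose that $H$ is block diagonal, and that $H^{\pm1}$ and their derivatives up to order two are $O((1+d)^C)$. Since $\hat u$ is harmonic and commutes with $\hat\alpha$ and $H$, formula (\ref{curv}) gives
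\begin{equation}\label{model}
\cF[\beta,H]=\cF[\hat\alpha,H]+O\big((1+d)^Ce^{-d/2}\big).
\end{equation}

Follow a block in $\theta$ until it returns to itself. It then forms a vector bundle over a finite cover of the circle, glued by a signed permutation. By Floquet's theorem its complexification has a trivialization $B(\theta)$ with
$$
dB\,B^{-1}+B\hat\alpha B^{-1}=(\Lambda+\mathcal N)\,d\theta,
$$
where $\Lambda+\mathcal N$ is a constant matrix in Jordan form with diagonal part $\Lambda$. By (T2) the periodic function $\log|\det B|$ has constant derivative. So we may assume that $|\det B|=1$. Let $L$ be a real diagonal matrix with $\tr L=0$ and $[L,\mathcal N]=\mathcal N$. On this block we define
$$
H=\big(B^*e^{2\psi L}B\big)^{\chi(d)},\qquad e^{\psi(t)}=\frac1{t-t_-}+\frac1{t_+-t},
$$
where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ near $(-\infty,1]$, and $\chi=1$ near $[2,\infty)$. Then $H=I$ near $t_\pm$, each block of $H$ has determinant one, and the growth conditions for (\ref{model}) hold.

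For $d\le2$ the curvature is bounded. For $d\ge2$, conjugation by $e^{\psi L}B$ turns $\cF[\hat\alpha,H]$ into $\cF[\tilde\beta,I]$, where
$$
\tilde\beta=\psi'L\,dt+(\Lambda+e^\psi\mathcal N)\,d\theta .
$$
The matrices $\Lambda$ and $\Lambda^*$ commute with each other and with $L$, $\mathcal N$, $\mathcal N^*$. Hence
$$
\cF[\tilde\beta,I]=O\big(|\psi''|+|\psi'|e^\psi+e^{2\psi}\big)=O(d^{-2}).
$$
Together with (\ref{model}), this shows that the total curvature of the neck is bounded. In the coordinate $z$ we have $|\cF(h_s)|\le C\rho^{-2}$.

It remains to see that $H$ changes the integral of (\ref{der}) only by $O(1/s)$. Since $\dot t_\pm=O(1/s)$, the norm of $H^{-1}\dot H$ with respect to $H$ is $O(1/s)$. This takes care of the last term of (\ref{der}).

In the first term write $u=(u-\hat u)+\hat u$. By (\ref{err}) and (\ref{model}), the part $u-\hat u$ contributes $O(s^{-1}(1+d)^Ce^{-d/2})$, both for $H$ and for $I$. For the other part,
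$$
-2\pi\tr\big(\hat u\,\cF[\beta,H]\big)=\tr\big(\hat u\,\partial_{\bar\zeta}\Theta\big)-\tr\big([\hat u,\beta_{\bar\zeta}]\,\Theta\big).
$$
The first trace involves only the traces of the diagonal blocks of $\Theta$. These are the same for $H$ as for $I$, because the blocks of $H$ have determinant one. The second trace involves only the off-diagonal blocks of $\Theta$, and by (\ref{err}) it is $O(s^{-1}(1+d)^Ce^{-d/2})$. Integrating and using (\ref{first}), we obtain
$$
\int_{\C\setminus\text{caps}}\tr\big(h_s^{-1}\dot h_s\,\cF(h_s)\big)\,dA=b+O(1/s).
$$

\subsection{The caps}

Let $u_p=\diag(u_j(p))$. The limit $U(p,f)=\lim_{r\to0}U(z,f)$ does not depend on $\theta\in\R$, because the gradient of $U(\cdot,f)$ is $O(r^{-1/2})$. It is a filtration with the weights $u_j(p)$, and each $T(\theta)$ splits it. If $p=x_k$, one turn around $p$ replaces $f$ by $(I\pm\sigma_kN)f$. In this case it follows that $U(p,Nf)\le U(p,f)$.

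Let $T_p$ be the value of $T$ at a fixed angle, and put
$$
V_p=e^{su_p}T_p(I+\ell_pN),\qquad \ell_p=-\frac{\sigma_k}{2\pi i}\log\frac{z-p}\rho\quad\text{if }p=x_k,
$$
with $\ell_p=0$ for the other points of $Z$. By Proposition \ref{p22}(a), $\Psi V_p^{-1}$ is analytic and invertible at $p$. In the cap we define
$$
h_s=V_p^*H_pV_p,\qquad H_p=\chi(r/\rho)\,M^*M+(1-\chi(r/\rho))I,\qquad M=VV_p^{-1}.
$$
This agrees with $V^*V$ near $r=2\rho$ and with $V_p^*V_p$ for $r\le\rho$. Hence the family $h_s$ is admissible, and its curvature vanishes for $r\le\rho$.

On the annulus $\rho\le r\le2\rho$ we have
$$
M=e^{s(u-u_p)}\,e^{su_p}Se^{-su_p},\qquad S=\big(TT_p^{-1}\big)\big(I-\ell_pT_pNT_p^{-1}\big).
$$
The matrix $S$ depends only on $z'=(z-p)/\rho$, and both its factors satisfy (\ref{tri}) for the weights $u_j(p)$. Let $S_0$ be its block diagonal part, the blocks now being the eigenspaces of $u_p$. Since $s(u-u_p)=O(s\rho^{1/2})=O(1/s)$, we get $M=S_0+O(1/s)$. Therefore
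$$
H_p=H_0(z')+O(1/s),\qquad H_0=\chi\,S_0^*S_0+(1-\chi)I,
$$
and the same holds for the derivatives with respect to $z'$. In the same way $\dot H_p=O(1/s)$ and $\dot V_pV_p^{-1}=u_p+O(1/s)$.

Since $V_p$ is analytic, $V_p\cF(h_s)V_p^{-1}=\cF(H_p)=O(\rho^{-2})$. So the total curvature of the cap is bounded. By (\ref{der}),
$$
\int_{\text{cap}}\tr\big(h_s^{-1}\dot h_s\,\cF(h_s)\big)dA=2\Re\int\tr\big(u_p\,\cF(H_0)\big)dA+O(1/s).
$$
On each block, $\tr\cF(H_0)=-\frac1{8\pi}\Delta\log\det H_0$. The diagonal blocks of the second factor of $S$ are unipotent. Hence this determinant depends only on $\theta$ near $r=2\rho$, and it equals one for $r\le\rho$. By Green's formula the integral on the right vanishes. This completes the proof of Proposition \ref{p51}.

\section{The final result}\label{s6}

By Theorem \ref{t41} and Proposition \ref{p51},
$$
\frac d{ds}\Big(\log D(s)+\cM(G_s)\Big)=-2cs+b+O(1/s),
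$$
and by Proposition \ref{p42}, $\cM(G_s)=O(\log s)$. Integration gives our main theorem.

\begin{theorem}\label{t61}
Let $v,w:\R\to[0,1]$ be nonzero step functions with compact support, and define $c$ and $b$ by (\ref{defc}) and (\ref{defb}). Then, as $s\to\infty$,
$$
\log\det(I-K_s)=-cs^2+bs+O(\log s).
$$
\end{theorem}

Proposition \ref{p42} also determines the size of $\varphi$. Since $N\one=0$, the function $U(\cdot,\one)$ is single-valued on $\C$. It is locally H\"older continuous with exponent $1/2$.

\begin{theorem}\label{t62}
Let $E$ and $F$ be finite unions of compact intervals of positive length. Let $U$ be the harmonic filtration for $v=\chi_E$, $w=\chi_F$, and put
\begin{equation}\label{defkappa}
\kappa=\max_{x\in E}U(x,\one).
\end{equation}
Then $\kappa>0$ and, as $s\to\infty$,
$$
\log\big(1-\|P_EQ_{sF}\|^2\big)=-2\kappa s+O(\log s).
$$
\end{theorem}
\begin{proof}
On the support of $\chi_\nu$, the matrix $V$ differs from $e^{su}T_\nu$ by a left factor which is bounded together with its inverse. Hence $\|V\one\|$ is comparable to $e^{sU(z,\one)}$. Moreover $H^{\pm1}=O(\log^Cs)$ and $\one^*h_s\one=\varphi^*G_s\varphi$. Proposition \ref{p42} therefore gives
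$$
s^{-C}e^{sU(z,\one)}\le\|\varphi(z)\|\le s^Ce^{sU(z,\one)}
$$
on bounded sets outside the caps. By the maximum principle and H\"older continuity, the upper bound holds in the caps as well. By Cauchy's estimate on circles of radius $\rho$, it also holds for $\varphi'$.

Let $\lambda_0=\|K_s\|=\|P_EQ_{sF}\|^2$. Proposition \ref{p22}(d) gives
$$
\frac{\lambda_0}{1-\lambda_0}\le s^Ce^{2\kappa s}.
$$
Since $E$ and $F$ contain intervals, $1-\lambda_0$ is exponentially small \cite{Fu}. Thus $\kappa>0$.

Conversely, $f=\varphi_j-\eta_j$ has spectrum in $sF$. By Lemma \ref{l23},
$$
\sup_\R|f|^2\le Cs\|f\|^2\le\frac{Cs}{1-\lambda_0}\int_{\R\setminus E}|f|^2dx\le\frac{Cs^2}{1-\lambda_0}.
$$
Evaluate this at a point of $E$ which lies outside the caps and within $O(\rho)$ of a point where the maximum (\ref{defkappa}) is attained. We obtain $(1-\lambda_0)^{-1}\ge s^{-C}e^{2\kappa s}$.
\end{proof}

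Let us evaluate the constants for the sine kernel, $w=\chi_{[-1,1]}$, and arbitrary $v$. Put $E=\{v=1\}$. Let $\vartheta(z)=z-\mu/z+\dots$ be the function which is analytic off $E$ and whose derivative is a monic polynomial divided by $\prod_{x\in\partial E}(z-x)^{1/2}$. It is real on $\R\setminus E$ and has positive imaginary part in the upper half-plane. For $v<1$ and $v=1$, respectively,
$$
I-vN=\begin{pmatrix}1&\frac{-v}{1-v}\\0&1\end{pmatrix}\begin{pmatrix}\frac1{1-v}&0\\ v&1-v\end{pmatrix},\qquad
I-N=\begin{pmatrix}1&2\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$
Together with (\ref{tri}), this shows that the harmonic filtration is split off the real axis by $I$, with the weights $\pm\Im\vartheta$. Applying Green's formula to (\ref{defb}) in both half-planes, we find
$$
c=\mu=\frac1\pi\int_E\Im\vartheta(x+i0)\,dx,\qquad b=\frac1\pi\int_{\R\setminus E}\log(1-v(x))\,\vartheta'(x)\,dx .
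$$
For $E=\emptyset$ this is the Szeg\H o-Kac term. For $v=\chi_{[-1,1]}$ we have $\vartheta=\sqrt{z^2-1}$, which gives Dyson's value $c=1/2$ and Fuchs' value $\kappa=1$. For one interval $E$ and general $v$, the formulas agree with \cite{Ch}.

In these special cases the coefficient of $\log s$ and the constant term are known as well. Our method does not determine them, and for several bands and several intervals they remain open.

\end{document}
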